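\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bt}{\mathbf t}
\newcommand{\bT}{\mathbf T}
\newcommand{\sM}{\mathscr M}
\newcommand{\sT}{\mathscr T}
\newcommand{\cK}{\mathcal K}
\newcommand{\I}[1]{\mathbf 1_{#1}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\bf The law of distances in the continuum limit\\ of the minimum spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the finite-dimensional distributions of the Brownian parabolic tree, the scaling limit of the minimum spanning tree of the complete graph. The Laplace transform of the distance between two typical points is a Stokes multiplier of the differential equation $(\psi^2w')'+2\psi^2w^2=0$, where $\psi$ is an Airy function. The subtrees spanned by more points are obtained from a triangular system of linear equations. This answers a question of Addario-Berry and Sen.

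We use the equation to express every moment of the typical distance through a recurrence with rational coefficients, and to show that this distance has an analytic density, asymptotic to $r^2/12$ at zero. We also prove that the typical distance and the diameter each exceed $x$ with probability $\exp(-(\sqrt2/3+o(1))x^{3/2})$.
\end{abstract}

\section{Introduction}

\subsection{Main results}

Give the edges of the complete graph on $[n]$ independent uniform weights, and let $M_n$ be the minimum spanning tree (MST), with its graph distance $d_n$. Addario-Berry, Broutin, Goldschmidt and Miermont \cite{ABGM} proved that $(M_n,n^{-1/3}d_n)$, with the uniform probability measure, converges in distribution for the Gromov--Hausdorff--Prokhorov (GHP) topology to a compact real tree $(\sM,d,\mu)$. Broutin and Marckert \cite{BM} constructed $\sM$ from a Brownian motion with parabolic drift, and named it the Brownian parabolic tree. In particular,
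\[n^{-1/3}d_n(1,2)\longrightarrow D\]
in distribution, where $D$ is the distance between two independent points of $\sM$ with law $\mu$. Our purpose is to identify the law of $D$, and more generally the joint law of the distances between any number of such points.

A \emph{shape} is a finite tree $\bt$ with $k\ge2$ labelled leaves whose other vertices have degree three. It is \emph{weighted} if each of its $2k-3$ edges carries a complex number $\sigma_e$. The tree $\sM$ is binary, and $\mu$ is carried by its leaves \cite{ABGM} and has no atoms \cite{AS}. So $k$ independent points with law $\mu$ span a subtree which has a shape $\bT$ and positive edge lengths $L=(L_e)$. For a weighted shape with $k$ leaves, set
\[S_\bt(\sigma)=\bE\big[e^{\sigma\cdot L}\,\I{\bT=\bt}\big],\qquad \sigma\cdot L=\sum_e\sigma_eL_e .\]
When $\bt$ is a single edge we omit it from the notation, so that $S(\sigma)=\bE[e^{\sigma D}]$.

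Cutting an edge $e$ of $\bt$ in its middle produces two weighted shapes $\bt_e^-$ and $\bt_e^+$. Each has one new leaf, and both halves of $e$ keep the weight $\sigma_e$. The names given to the leaves will play no role. Finally, let
\[\psi(z)=\Ai\big(2^{1/3}e^{2\pi i/3}z\big),\qquad y=\sqrt{2z},\qquad \Sigma=\{z:-\tfrac{2\pi}3\le\arg z\le0\}.\]

\begin{thm}[Finite-dimensional distributions]\label{thm:main}
There is a unique family of functions $w_\bt$, indexed by the weighted shapes and each holomorphic for large $|z|$ in $\Sigma$, such that
\begin{equation}\label{eq:ode}
\frac12\,w_\bt''+\frac{\psi'}{\psi}\,w_\bt'+\sum_{e}w_{\bt_e^-}\,w_{\bt_e^+}=0
\end{equation}
and, as $z\to\infty$ in $\Sigma$,
\begin{equation}\label{eq:bc}
w_\bt=y^{-1}+\sigma y^{-2}+o(y^{-2})\quad\text{if }k=2,\qquad\quad w_\bt\sim y^{3-2k}\quad\text{if }k\ge3 .
\end{equation}
For all real weights, $S_\bt(\sigma)$ is finite and
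\begin{equation}\label{eq:stokes}
S_\bt(\sigma)=\lim_{z\to+\infty}\ 2\,(2y)^{-k}\,e^{2y^3/3}\,\im w_\bt(z).
\end{equation}
\end{thm}

For a single edge, \eqref{eq:ode} reads $(\psi^2w')'+2\psi^2w^2=0$. For $k\ge3$ it is linear in $w_\bt$ once the functions for smaller shapes are known. The asymptotic expansion of $w_\bt$ in powers of $1/y$ has real coefficients, so the imaginary part in \eqref{eq:stokes} is smaller than all its terms. The constant in front of such a term is called a Stokes multiplier.

The coefficients of the expansion give the moments of $D$. Define positive rational numbers $w_{j,p}$, $j,p\ge0$, by $w_{0,0}=w_{0,1}=1$, $w_{-1,p}=0$ and, writing $a=3j+p+1$,
\begin{equation}\label{eq:rec2}
a\,w_{j,p}=\frac{(a-1)(a-3)}2\,w_{j-1,p}+\sum_{i=1}^j\frac{a-3i}{3i-1}\,w_{i,0}\,w_{j-i,p}+\sum_{i=0}^j\sum_{l=0}^p w_{i,l}\,w_{j-i,p-l}.
\end{equation}
Apart from the two initial cases, this is a nondegenerate linear equation for $w_{j,p}$. For example $w_{1,0}=1$, $w_{2,0}=\frac{25}8$, $w_{1,1}=\frac73$ and $w_{2,1}=\frac{353}{36}$.

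\begin{thm}[Moments]\label{thm:moments}
For every $p\ge1$, the sequence $w_{j,p}\big/\prod_{i=1}^j\frac{3i+p}2$ increases with $j$ from $1$ to a finite limit $v_p$, and
\[\bE[D^p]=\frac\pi3\,\Big(\frac23\Big)^{p/3}\frac{p!}{\Gamma(1+p/3)}\;v_p .\]
\end{thm}

We can also analyse \eqref{eq:ode} uniformly in $\sigma$. This describes both ends of the distribution.

\begin{thm}[Short distances]\label{thm:density}
The law of $D$ has a density $f$ which is real analytic on $(0,\infty)$, and
\[f(r)=\frac{r^2}{12}+O\big(r^3\log(1/r)\big)\qquad\text{as }r\to0 .\]
In particular, the expected mass of the ball of radius $r$ around a typical point of $\sM$ is asymptotic to $r^3/36$.
\end{thm}

\begin{thm}[Long distances]\label{thm:tail}
As $x\to\infty$,
\[\log\bP(D>x)\sim\log\bP(\diam\sM>x)\sim-\frac{\sqrt2}{3}\,x^{3/2}.\]
\end{thm}

For $k=2$ and $\sigma=0$ the solution is $w=(\psi'/\psi)'$. For other weights we have no expression in classical special functions, for either $w$ or $S$. We also do not identify the law of the diameter beyond its tail. Extrapolating the first terms of \eqref{eq:rec2} suggests that $\bE[D]\approx3.3$; this numerical value is neither proved nor used.

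\subsection{Motivation and history of related results}

\noindent\textsc{Distances in the minimum spanning tree.}
Frieze and McDiarmid \cite{FM} asked for the likely shape of $M_n$ and for the order of its diameter. Paths of the MST are the optimal paths in strong disorder, and in that setting the scale $n^{1/3}$ was predicted by Braunstein et al.\ \cite{Br}. It was established by Addario-Berry, Broutin and Reed \cite{ABR}. The scaling limit and its Minkowski dimension were obtained in \cite{ABGM}, and its Hausdorff dimension in \cite{BM}; both equal $3$. Addario-Berry and Sen \cite{AS} showed that the MST of a random $3$-regular graph converges to $6^{1/3}\sM$, so our results apply to that model too. The distribution of the typical distance is the first of the open questions about $\sM$ listed in their introduction.

For the uniform spanning tree the answer is classical. The typical distance in the Brownian continuum random tree (CRT) is Rayleigh, and Aldous \cite{Al93} found all the finite-dimensional distributions. Explicit laws are also known for the limits of critical random graphs \cite{ABG10}. The tree $\sM$ arises from those graphs by breaking a number of cycles that tends to infinity, and each cut changes the law of the later ones. The construction of \cite{BM} avoids cycle breaking, and expresses distances as limits along a recursion of infinite depth. To our knowledge, neither description has so far produced a formula for the law of $D$ or for any of its moments.

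\medskip
\noindent\textsc{About the two tails.}
Cubic volume growth for the local limit of $M_n$ was studied in \cite{JR,Ad,NT}, and most recently by Makowiec \cite{Mak} through the probability that $M_n$ contains a fixed forest. In those works $n\to\infty$ before the radius grows, whereas Theorem~\ref{thm:density} concerns radii of order $n^{1/3}$. The power $x^{3/2}$ appears, with an unspecified constant, in the upper bound of Nachmias and Peres \cite{NP} for the diameter of critical percolation clusters.

\medskip
\noindent\textsc{Connected graphs and the Airy function.}
Counting connected graphs by removing one edge is due to Wright \cite{Wr}. Spencer \cite{Sp} related Wright's constants to the area under a Brownian excursion, whose transform Louchard \cite{Lo} had expressed through the Airy function; see also \cite{FSS,Ja}. The case $k=2$, $\sigma=0$ of Sections~\ref{sec:rec} and~\ref{sec:exist} is a version of this theory. Weighting a spanning tree by the probability that Kruskal's algorithm selects it is also familiar from the forest formulas of constructive field theory \cite{BK,RW}.

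\subsection{Intuition and techniques}

Consider a connected graph with randomly ordered edges and two marked vertices, and remove the heaviest edge. If the graph stays connected, its MST does not change. If it splits and the marks stay together, their distance does not change. Otherwise the distance is one more than the sum of two distances of the same kind, one in each piece. So Wright's decomposition can keep track of distances in the MST, and the three cases give the three terms of \eqref{eq:ode}. Here $z$ is conjugate to the mass $m$ of the component.

At first \eqref{eq:ode} is only an identity between divergent series. Indeed, the total weight $Z(m)$ of the components of mass $m$ grows like $e^{m^3/24}$, and has no Laplace transform. A theorem of \cite{BM} resolves this: the MSTs for all values of the surplus are obtained from a single CRT, biased by the powers of one random variable $A$. Summing over the surplus produces the factor $\exp(m^{3/2}A)$, which has modulus one when $\arg m=\pm\pi/3$. We take the Laplace transform along these two rays.

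The tree $\sM$ corresponds to $m\to+\infty$. The difference between the two transforms is an integral along a contour which can be pushed to the right, towards a saddle point at $m=2y$. This is why the law of $\sM$ appears in the exponentially small imaginary part of $w_\bt$. That imaginary part solves a linear equation, which we can control precisely.

\subsection{Organization of the paper}

Section~\ref{sec:not} fixes the notation and states the known results that we use. The recurrence is proved in Section~\ref{sec:rec}, and the differential equation is studied in Section~\ref{sec:ode}. Theorems~\ref{thm:main} and~\ref{thm:moments} are proved in Section~\ref{sec:jump}, and Theorems~\ref{thm:density} and~\ref{thm:tail} in Section~\ref{sec:tails}.

\section{Notation and preliminaries}\label{sec:not}

The letters $c,C$ denote positive constants which may change from line to line. A function of $z$ is also regarded as a function of $y=\sqrt{2z}$. Primes denote $d/dz$ and dots denote $d/dy$, so that $\dot w=yw'$. Fractional powers are principal. The surplus of a connected graph with $n$ vertices and $n-1+j$ edges is $j$.

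\medskip
\noindent\textbf{Graphs with a given surplus.}
Let $A$ be the area under a standard Brownian excursion, and let $\sT$ be the convex minorant tree of the same excursion. All that we need about their joint law is the following.

\begin{thm}[{\cite[Theorem 1.3]{BM}}]\label{thm:BM}
Fix $j\ge0$. Take the MST of a uniform connected graph on $[n]$ with surplus $j$, divide distances by $\sqrt n$, and equip it with the uniform probability measure. It converges in distribution, for the GHP topology, to $\sT$ under the law biased by $A^j$. In particular $\sT$ is a Brownian CRT.
\end{thm}

Both $A$ and $\diam\sT$ have sub-Gaussian tails. The number $c(n,j)$ of connected graphs on $[n]$ with surplus $j$ satisfies \cite{Wr,Sp}
\begin{equation}\label{eq:wright}
c(n,j)\sim n^{n-2+3j/2}\,\bE[A^j]/j!\qquad(n\to\infty).
\end{equation}
The known asymptotics of the moments of $A$ (see \cite{Ja}) may be written as
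\begin{equation}\label{eq:uj}
u_j:=\frac{2^{(3j-1)/2}\,\Gamma(\frac{3j-1}2)}{\sqrt{2\pi}\,j!}\,\bE[A^j]\sim\frac1\pi\Big(\frac32\Big)^j(j-1)!\qquad(j\to\infty).
\end{equation}

\noindent\textbf{The critical window.}
For $m>0$, let $\bP_m$ be the law of $\sT$ with distances multiplied by $\sqrt m$, under the bias $\exp(m^{3/2}A)$. The measure on the tree remains a probability measure. Set
\[Z(m)=(2\pi)^{-1/2}m^{-5/2}\,\bE[\exp(m^{3/2}A)].\]
Let $p_n(\lambda)=n^{-1}+\lambda n^{-4/3}$. By \cite[Theorem 1.2]{ABGM}, the MSTs of the components of $G(n,p_n(\lambda))$, with distances divided by $n^{1/3}$ and masses by $n^{2/3}$, converge to a sequence $(\sM_\lambda^i)_{i\ge1}$ for the $\ell^4$ version of the GHP distance. Moreover $\sM^1_\lambda$, with its measure normalized, converges in distribution to $\sM$ as $\lambda\to\infty$.

The masses of the $\sM_\lambda^i$ are the ranked lengths of the excursions of $B_t+\lambda t-t^2/2$ above its running minimum, where $B$ is a Brownian motion \cite{Al97}. They form a point process with intensity \cite{JS}
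\begin{equation}\label{eq:intensity}
Z(m)\exp\big(-m^3/6+\lambda m^2/2-\lambda^2m/2\big)\,dm .
\end{equation}
The largest mass $m_\lambda$ tends to infinity in probability with $\lambda$. Given the masses, a component of mass $m$ has surplus $j$ with probability proportional to $m^{3j/2}\bE[A^j]/j!$ \cite{ABG12,JS}. Given its size and surplus, a discrete component is uniform. So by Theorem~\ref{thm:BM}, a tree $\sM_\lambda^i$ of mass $m$ has conditional law $\bP_m$ once its measure is normalized.

\medskip
\noindent\textbf{The Airy function.}
We have $\psi''=2z\psi$, and $\psi$ has no zero in $\Sigma$. The standard asymptotics \cite{Ol} give, for a nonzero constant $c_\psi$,
\begin{equation}\label{eq:psi}
\psi^2=c_\psi\,y^{-1}e^{2y^3/3}\big(1+O(y^{-3})\big)\qquad(z\to\infty\text{ in }\Sigma).
\end{equation}
On the real axis $\psi$ is a constant multiple of $(\Bi+i\Ai)(2^{1/3}z)$. There we write $\psi'/\psi=\beta-i\rho$ with $\beta,\rho$ real. The Wronskian of $\Ai$ and $\Bi$ gives $\rho=2^{1/3}\pi^{-1}/(\Ai^2+\Bi^2)(2^{1/3}z)$, and hence
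\begin{equation}\label{eq:rho}
\rho'=-2\beta\rho,\qquad \rho=y\,e^{-2y^3/3}\big(1+O(y^{-3})\big),\qquad \beta\sim y,\qquad\beta'=y^{-1}+O(y^{-4}).
\end{equation}

\section{Removing the heaviest edge}\label{sec:rec}

In expectations that involve $A$, the pair $(\bT,L)$ refers to independent points sampled in $\sT$. For a weighted shape $\bt$ with $k$ leaves and $j,p\ge0$, put
\begin{equation}\label{eq:coef}
a=3j+p+2k-3,\qquad w^\bt_{j,p}=\frac{2^{a/2}\,\Gamma(a/2)}{\sqrt{2\pi}\,j!\,p!}\,\bE\big[A^j(\sigma\cdot L)^p\,\I{\bT=\bt}\big],\qquad w^\bt_{-1,p}=0 .
\end{equation}

\begin{prop}\label{prop:rec}
For all $j,p\ge0$,
\[a\,w^\bt_{j,p}=\frac{(a-1)(a-3)}2\,w^\bt_{j-1,p}+\sum_{i=1}^j(a-3i)\,u_i\,w^\bt_{j-i,p}+\sum_e\sum_{i=0}^j\sum_{l=0}^pw^{\bt_e^-}_{i,l}\,w^{\bt_e^+}_{j-i,p-l}.\]
\end{prop}

For a single edge we have $w^\bt_{j,0}=(3j-1)u_j$ when $j\ge1$, and the Rayleigh moments give $w^\bt_{0,p}=\sigma^p$. The proposition then reduces to \eqref{eq:rec2}, and shows that $w^\bt_{j,p}=\sigma^pw_{j,p}$.

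\begin{proof}
An \emph{embedding} of $\bt$ in a finite tree maps the vertices of $\bt$ to vertices of the tree, in such a way that the paths corresponding to the edges of $\bt$ are edge-disjoint. Their lengths $\ell=(\ell_e)$ may vanish. An embedding is determined by the images of the leaves, since each inner vertex goes to the median of three of them. If $k$ vertices are the distinct leaves of a binary subtree, they come from an embedding exactly when that subtree has shape $\bt$.

Let $N^\bt(n,j)$ be the sum, over the connected graphs on $[n]$ with surplus $j$, of the expectation of $\sum e^{\sigma\cdot\ell}$. The inner sum is over the embeddings of $\bt$ in the MST, and the expectation is over a uniform order of the edges. Define
\[N^\bt_j=\sum_nN^\bt(n,j)\frac{x^n}{n!},\qquad \mathsf C_j=\sum_nc(n,j)\frac{x^n}{n!},\qquad\vartheta=x\frac d{dx},\]
and regard $N_j^\bt$ as a formal power series in $\sigma$.

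\emph{An exact identity.} The number $(n-1+j)N^\bt(n,j)$ is the same sum over graphs with a distinguished edge, conditioned to be the heaviest. There are three cases.
\begin{itemize}
\item The edge is not a bridge. Removing it leaves a connected graph with surplus $j-1$ and the same MST. It can be put back in $\binom n2-(n-2+j)$ ways.
\item It is a bridge which the embedding does not use. The embedding then lies on one side, and the bridge joins any vertex of that side to any vertex of the other.
\item It is a bridge on the path that represents $e$. Removing it leaves embeddings of $\bt_e^-$ and $\bt_e^+$ in the two sides, and the images of the new leaves are its endpoints.
\end{itemize}
In the last two cases the orders on the two sides are independent and uniform, and the MST consists of the bridge and the MSTs of the sides. Therefore
\begin{align}
(1-\vartheta\mathsf C_0)\,\vartheta N^\bt_j+(j-1)N^\bt_j
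={}&\big(\tfrac12\vartheta^2-\tfrac32\vartheta+2-j\big)N^\bt_{j-1}+\sum_{i=1}^j\vartheta\mathsf C_i\;\vartheta N^\bt_{j-i}\notag\\
&+\sum_ee^{\sigma_e}\sum_{i=0}^jN_i^{\bt_e^-}N_{j-i}^{\bt_e^+}.\label{eq:exact}
\end{align}

\emph{Passing to the limit.} We first check that moments converge in Theorem~\ref{thm:BM}. The connected graphs with a given depth-first tree $T$ are obtained by adding to $T$ any subset of a set of $q(T)$ permitted edges \cite{ABG12}. The depth-first tree of a uniform graph with surplus $j$ is thus a uniform tree biased by $\binom{q(T)}j$. By \eqref{eq:wright}, $\bE\binom{q(T)}i$ is of order $n^{3i/2}$ for each $i$, so the normalized bias is bounded in $L^2$. Every simple path of the graph has length at most $(j+1)(1+\diam T)$, and $n^{-1/2}\diam T$ has bounded moments of all orders for a uniform tree \cite{FO}. The Cauchy--Schwarz inequality gives the required uniform integrability.

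Random points of $\sT$ almost surely span a binary tree with positive edge lengths. By Theorem~\ref{thm:BM}, \eqref{eq:wright} and Stirling's formula, the part of $N^\bt(n,j)/n!$ of degree $p$ in $\sigma$ is therefore
\[e^nn^{a/2-1}\Big(\frac{w^\bt_{j,p}}{2^{a/2}\Gamma(a/2)}+o(1)\Big).\]
Set $x=e^{-1-z}$ and let $z\downarrow0$. Comparing sums with integrals, the parts of degree $p$ of $N_j^\bt$, $\vartheta N_j^\bt$ and $\vartheta^2N_j^\bt$ are $w^\bt_{j,p}+o(1)$ times
\[y^{-a},\qquad a\,y^{-a-2},\qquad a(a+2)\,y^{-a-4},\]
respectively. In the same way $\vartheta\mathsf C_i\sim u_iy^{1-3i}$ for $i\ge1$. Also $1-\vartheta\mathsf C_0\sim y$, because $\vartheta\mathsf C_0=x\exp(\vartheta\mathsf C_0)$.

Take the part of degree $p$ in \eqref{eq:exact}, multiply by $y^{a+1}$, and let $y\downarrow0$. The shapes $\bt_e^\pm$ have $k+2$ leaves in total, so the exponents in each product of the last sum add up to $a+1$. The nonconstant terms of $e^{\sigma_e}$ lower this exponent and do not contribute. The limit is the stated identity.
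\end{proof}

\section{The differential equation}\label{sec:ode}

\subsection{Existence of the solutions}\label{sec:exist}

Define
\begin{equation}\label{eq:W}
W_\bt(m)=\frac{m^{k-5/2}}{\sqrt{2\pi}}\,\bE\big[\exp\big(m^{3/2}A+m^{1/2}\sigma\cdot L\big)\I{\bT=\bt}\big]=\sum_{j,p\ge0}w^\bt_{j,p}\,\frac{m^{a/2-1}}{2^{a/2}\Gamma(a/2)}.
\end{equation}
The function $m^{1/2}W_\bt(m)$ is entire in $\sqrt m$. For $m>0$,
\begin{equation}\label{eq:ratio}
\bE_m\big[e^{\sigma\cdot L}\I{\bT=\bt}\big]=\frac{W_\bt(m)}{m^kZ(m)}.
\end{equation}
On the ray $\arg m=\pi/3$ we have $|\exp(m^{3/2}A)|=1$. Since $\diam\sT$ is sub-Gaussian, $W_\bt$ grows at most exponentially there. So
\begin{equation}\label{eq:w}
w_\bt(z)=\int_0^{\infty e^{i\pi/3}}e^{-zm}\,W_\bt(m)\,dm
\end{equation}
is holomorphic in a half-plane which contains all large $z\in\Sigma$. By Watson's lemma it has the asymptotic expansion $\sum_{j,p}w^\bt_{j,p}y^{-a}$ in $\Sigma$, which may be differentiated term by term.

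\begin{prop}\label{prop:exist}
The functions \eqref{eq:w} satisfy \eqref{eq:ode} and \eqref{eq:bc}. For a single edge of weight zero, $w=(\psi'/\psi)'$.
\end{prop}

\begin{proof}
The shape spanned by $k$ points of the CRT is uniform among the $(2k-5)!!$ possibilities \cite{Al93}. This gives $w^\bt_{0,0}=1$. Together with $w^\bt_{0,1}=\sigma$ for $k=2$, it proves \eqref{eq:bc}.

Let $\mathcal A$ be the set of transforms, as in \eqref{eq:w}, of functions $m^{-1/2}\Phi(\sqrt m)$ which grow at most exponentially on the ray and for which $\Phi$ is entire. These functions are stable under convolution and under multiplication by $m$. Hence $\mathcal A$ is stable under products and differentiation. An element of $\mathcal A$ with zero asymptotic expansion vanishes, because all the Taylor coefficients of $\Phi$ do.

The set $\mathcal A$ contains $1/y$ and all the $w_\bt$. It also contains the transform $u$ of $mZ(m)-(2\pi)^{-1/2}m^{-3/2}$, whose expansion is $\sum_{j\ge1}u_jy^{1-3j}$. Since $(y^{-a})'=-ay^{-a-2}$, Proposition~\ref{prop:rec} says that
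\[w_\bt'+\frac1y\Big(\frac12w_\bt''-u\,w_\bt'+\sum_ew_{\bt_e^-}w_{\bt_e^+}\Big)\in\mathcal A\]
has zero expansion. This proves \eqref{eq:ode} with $b=y-u$ in place of $\psi'/\psi$.

For a single edge of weight zero, $W=m^2Z$ and so $w=b'$. The equation becomes $(b'+b^2)''=0$. As $b'+b^2-2z\to0$, we get $b'+b^2=2z$. Thus $\exp\int b$ solves the same Airy equation as $\psi$. It decays along $\arg z=-2\pi/3$, where $y^3<0$, so it is a multiple of $\psi$. Hence $b=\psi'/\psi$.
\end{proof}

\subsection{An integral form and uniqueness}

Let $\omega=e^{-3\pi i/4}$. For large $y$ with $-\pi/4\le\arg y\le0$ and $t\ge0$, put $y_t=(y^3+\omega t)^{1/3}$. Then $|y_t|^3\ge c(|y|^3+t)$, so the path from $y$ to $y_t$ has length at most $Ct|y|^{-2}$. Define
\[\cK\phi(y)=\frac{2y}{\psi(y)^2}\int_\infty^y\eta\,\psi(\eta)^2\phi(\eta)\,d\eta ,\]
where the integral follows this path and $\psi$ is read as a function of $y$. By \eqref{eq:psi},
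\begin{equation}\label{eq:K}
\cK\phi(y)=\int_0^\infty\Big(-\frac{2\omega}3\Big)e^{2\omega t/3}\Big(1+O\big((1+t)|y|^{-3}\big)\Big)\phi(y_t)\,dt .
\end{equation}
The main part of this kernel decays exponentially and has integral one. The relation $\dot w=-\cK\phi$ implies $\frac12w''+(\psi'/\psi)w'+\phi=0$. The converse holds if $w'$ and $\phi$ are bounded along the paths.

\begin{lem}\label{lem:unique}
The system \eqref{eq:ode}--\eqref{eq:bc} has at most one solution.
\end{lem}

\begin{proof}
We use induction on $k$. When $k\ge3$, cutting one of the $k$ edges that end in a leaf produces $\bt$ itself and a single edge. Cutting any other edge produces two smaller shapes. For every $k\ge2$, the difference $\phi$ of two candidates for $w_\bt$ therefore satisfies
\[\tfrac12\phi''+(\psi'/\psi)\phi'+V\phi=0,\qquad V=k/y+O(y^{-2}),\qquad\phi=o(y^{-k}).\]
Work on the ray $\arg y=-\pi/4$. It is interior to $\Sigma$, so $\phi'$ is bounded there by Cauchy's estimate, and $\dot\phi=-\cK(V\phi)$. The points $y_t$ move outwards along the same ray.

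Let $M(y)=\sup_t|y_t^k\phi(y_t)|$. By \eqref{eq:K}, $|\dot\phi(y_t)|\le CM(y)|y|^{-k-1}$. It follows that
\[(V\phi)(y_t)=k\phi(y)/y+O\big((1+t)M(y)|y|^{-k-2}\big).\]
Using \eqref{eq:K} again, the derivative of $y^k\phi$ is $O(M(y)|y|^{-2})$. Integration from infinity gives $M(y)\le CM(y)/|y|$. So $\phi$ vanishes far out on the ray, and hence identically.
\end{proof}

\subsection{Estimates which are uniform in the weight}

In this section $\bt$ is a single edge. For $y_0>0$, let
\[\Omega(y_0)=\big\{(y_0^3+t_1+\omega t_2)^{1/3}:t_1,t_2\ge0\big\}.\]
This set contains $[y_0,\infty)$ and is stable under $y\mapsto y_t$. Its points satisfy $-\pi/4\le\arg y\le0$ and $|y|\ge cy_0$.

\begin{prop}\label{prop:uniform}
There are absolute constants $y_*$ and $C$ with the following property. If $y_0\ge y_*$ and $|y-\sigma|\ge1$ on $\Omega(y_0)$, then $w$ extends to a solution of \eqref{eq:ode} on $\Omega(y_0)$, and there
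\[\Big|\frac1w-(y-\sigma)\Big|\le\frac C{|y|}\le\frac12,\qquad\quad\Big|\frac{\dot w}{w^2}+1\Big|\le\frac C{|y|^2}.\]
\end{prop}

\begin{proof}
In terms of $q=1/w$, the equation $\dot w=-\cK(w^2)$ reads $\dot q=q^2\cK(q^{-2})$. Consider the functions $\epsilon$ which are continuous on $\Omega(y_0)$, holomorphic in its interior, and satisfy $\|\epsilon\|:=\sup|y^2\epsilon(y)|\le R$. The absolute constant $R$ is chosen below. Put
\[q(y)=y-\sigma-\int_y^\infty\epsilon(\eta)\,d\eta,\qquad \mathcal F\epsilon=q^2\cK(q^{-2})-1,\]
where the integral follows $t\mapsto(y^3+t)^{1/3}$ and is at most $C\|\epsilon\|/|y|$ in modulus.

If $y_*$ is large in terms of $R$, then $|q|\ge\frac12$ and $|\dot q|\le2$. Hence
\[\Big|\frac{q(y)}{q(y_t)}-1\Big|=\frac{|q(y)-q(y_t)|}{|q(y_t)|}\le\frac{Ct}{|y|^2}.\]
By \eqref{eq:K}, $\|\mathcal F\epsilon\|$ is bounded by a constant which does not depend on $R$. We take $R$ to be that constant.

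Suppose that $\|\epsilon_1-\epsilon_2\|=r$. Then $|q_1-q_2|\le Cr/|y|$ along the path, and the increment of $q_1-q_2$ between $y$ and $y_t$ is at most $Crt|y|^{-4}$. So the two ratios $q_i(y)/q_i(y_t)$ differ by at most $Crt|y|^{-3}$, and $\|\mathcal F\epsilon_1-\mathcal F\epsilon_2\|\le Cr/y_0$. For large $y_*$ the map $\mathcal F$ is a contraction, and its fixed point gives a solution with the stated bounds.

It remains to recognize this solution. By its asymptotic expansion, the function \eqref{eq:w} has $q=y-\sigma+O(y^{-2})$ and $\dot q=1+O(y^{-3})$, with constants that depend on $\sigma$. It therefore gives a fixed point of $\mathcal F$ on $\Omega(y_1)$ for some large $y_1$. So does the restriction of the fixed point just found, and the two coincide.
\end{proof}

\section{The jump across the real axis}\label{sec:jump}

Let $w_\bt^*$ be the transform of $W_\bt$ along the ray $\arg m=-\pi/3$. For real $z$, it is the complex conjugate of the function $w_\bt$ with conjugate weights. For large real $z$, set
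\[I_\bt=\frac{w_\bt-w_\bt^*}{2i},\qquad J_\bt=\frac{w_\bt+w_\bt^*}2 .\]
When the weights are real, these are the imaginary and real parts of $w_\bt$. We shall show that $I_\bt$ determines the growth of $W_\bt$ on the positive axis, and then obtain its asymptotics from \eqref{eq:ode}.

\subsection{An inversion formula}

\begin{lem}\label{lem:inv}
There are constants $\alpha\in(0,1)$, $C_1$ and $C$, depending only on $k$, such that the following hold for all complex weights.
\begin{enumerate}
\item[i)] As $z\to+\infty$ with $\sigma$ fixed, $I_\bt=O(e^{-2\alpha y^3/3})$.
\item[ii)] For all $z_1\ge C_1(1+|\sigma|^2)$ and $m\ge1$,
\[\Big|W_\bt(m)-\frac1\pi\int_{z_1}^\infty e^{zm}I_\bt(z)\,dz\Big|\le Ce^{z_1m}.\]
\end{enumerate}
\end{lem}

\begin{proof}
For $r\ge0$, let $\Gamma_r$ be the contour $r+e^{\pm i\pi/3}\R_+$, oriented upwards. Then
\[I_\bt(z)=\frac1{2i}\int_{\Gamma_0}e^{-z\zeta}\,W_\bt(\zeta)\,d\zeta .\]
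Between $\Gamma_0$ and $\Gamma_r$ we have $\re\zeta\ge|\zeta|/2$ and $\re\zeta^{3/2}\le\frac32r|\zeta|^{1/2}$. In this region, the Cauchy--Schwarz inequality and the sub-Gaussian tails give
\[|W_\bt(\zeta)|\le C|\zeta|^{-1/2}\exp\big(C(1+r^2+|\sigma|^2)|\zeta|\big).\]
So for a suitable $C_1$ and all $z\ge C_1(1+r^2+|\sigma|^2)$, the integrand is at most $C|\zeta|^{-1/2}e^{-z|\zeta|/4}$, and we may move the contour to $\Gamma_r$. The choice $r^2=z/(2C_1)$ proves \emph{i)}.

For \emph{ii)}, replace the part of $\Gamma_0$ in the disc $|\zeta|\le4m$ by the arc of the circle which crosses the positive axis. On the new contour $\Gamma$ we have $\re\zeta\ge2m$. By Fubini's theorem,
\[\int_{z_1}^\infty e^{zm}I_\bt(z)\,dz=\frac1{2i}\int_\Gamma\frac{e^{z_1(m-\zeta)}}{\zeta-m}\,W_\bt(\zeta)\,d\zeta .\]
Moving $\Gamma$ back to $\Gamma_0$ produces $\pi W_\bt(m)$ from the pole at $m$. The remaining integral is at most $Ce^{z_1m}$, by the bound above with $r=0$.
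\end{proof}

\subsection{The linear equation for the jump}

The function $w_\bt^*$ solves \eqref{eq:ode} with $\beta+i\rho$ in place of $\beta-i\rho$. Subtracting the two equations gives
\begin{equation}\label{eq:jump}
\tfrac12I_\bt''+\beta I_\bt'+\sum_e\big(J_{\bt_e^-}I_{\bt_e^+}+I_{\bt_e^-}J_{\bt_e^+}\big)=\rho\,J_\bt' .
\end{equation}
The next lemma shows that the rapidly decaying solutions of such an equation nearly satisfy an equation of first order. For real $y$ and $t\ge0$, write $\eta_t=(y^3+3t/2)^{1/3}$. Note that $d\eta_t/dt\le y^{-2}$.

\begin{lem}\label{lem:linear}
Let $I$ solve $\frac12I''+\beta I'+VI=\rho F$ for $y\ge y_0$, with $V,F$ continuous, $I'\to0$ and $I=O(e^{-2\alpha y^3/3})$. Put $P=V-\beta'$. Let $\gamma$ be a nonvanishing differentiable function, and let $g>0$ and $1\le\delta(y)\le y$. Suppose that for all $y\ge y_0$ and $t\ge0$,
\[|P(\eta_t)|\le\frac{C_0}{\delta(y)},\qquad\Big|P(\eta_t)-\frac{\dot\gamma(y)}{\gamma(y)}\Big|\le\frac{C_0(1+t)}{\delta(y)^2},\qquad|F(\eta_t)|\le C_0(1+t)^kg(y).\]
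There is $C=C(C_0,\alpha,k)$ such that, if $y_0\ge C$, then $H=I/(\rho\gamma)$ satisfies
\[\Big|\dot H(y)+\frac1{\gamma(y)}\int_0^\infty e^{-t}F(\eta_t)\,dt\Big|\le C\Big(\frac{|H(y)|}{\delta(y)^2}+\frac{g(y)}{y^2|\gamma(y)|}\Big)\qquad(y\ge y_0).\]
\end{lem}

\begin{proof}
Let $h=I/\rho$. Since $\rho'=-2\beta\rho$, the equation becomes $(\rho h')'=2\rho(F-Ph)$, and $\rho h'=I'+2\beta I\to0$. Integrating from infinity and using \eqref{eq:rho}, we find
\begin{equation}\label{eq:h}
\dot h(y)=\int_y^\infty2y\eta\,\frac{\rho(\eta)}{\rho(y)}\,(Ph-F)(\eta)\,d\eta=\int_0^\infty e^{-t}\big(1+O(y^{-3})\big)(Ph-F)(\eta_t)\,dt .
\end{equation}
Fix $y$, and write $\delta=\delta(y)$ and $g=g(y)$. The decay of $I$ ensures that $M=\sup_te^{-(1-\alpha)t}|h(\eta_t)|$ is finite. Applying \eqref{eq:h} at the point $\eta_t$ gives $|\dot h(\eta_t)|\le C(M/\delta+g)e^{(1-\alpha)t}$, and hence
\[|h(\eta_t)-h(y)|\le Cy^{-2}(M/\delta+g)\,e^{(1-\alpha)t}.\]
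For large $y_0$ this implies $M\le2|h(y)|+Cgy^{-2}$. So the last display also holds with $|h(y)|$ in place of $M$.

In \eqref{eq:h} we now replace $h(\eta_t)$ by $h(y)$ and $P(\eta_t)$ by $\dot\gamma(y)/\gamma(y)$, and drop the term $O(y^{-3})$. The total error is at most $C(|h(y)|\delta^{-2}+gy^{-2})$. Division by $\gamma(y)$ completes the proof.
\end{proof}

\subsection{The finite-dimensional distributions: Proof of Theorem~\ref{thm:main}}

Existence and uniqueness are Proposition~\ref{prop:exist} and Lemma~\ref{lem:unique}. We prove that, for all complex weights,
\begin{equation}\label{eq:limit}
\lim_{z\to+\infty}\frac{I_\bt}{(2y)^{k-1}\rho}=\lim_{m\to\infty}\bE_m\big[e^{\sigma\cdot L}\I{\bT=\bt}\big]=S_\bt(\sigma).
\end{equation}
By \eqref{eq:rho}, this gives \eqref{eq:stokes}. Constants may depend on $\sigma$ in this section.

\emph{The first limit exists.} We argue by induction on $k$. In \eqref{eq:jump}, the coefficient of $I_\bt$ is a sum of $k$ functions $J$ of single edges, so it equals $V=k/y+O(y^{-2})$. Each other term of the sum is a product $I_{\bt_1}J_{\bt_2}$, where $\bt_1$ has at most $k-1$ leaves and $\bt_2$ at least three. By the induction hypothesis and \eqref{eq:bc}, it is $O(y^{k-2}\rho\cdot y^{-3})$. Also $J_\bt'=O(y^{1-2k})=O(y^{k-5})$.

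So Lemma~\ref{lem:linear} applies with $\gamma=y^{k-1}$, $\delta=y$ and $g=y^{k-5}$, the decay being provided by Lemma~\ref{lem:inv}~\emph{i)}. It gives $|\dot H|\le Cy^{-2}|H|+Cy^{-4}$. By Gr\"onwall's lemma $H$ is bounded, and then it converges. Let $\tilde S_\bt(\sigma)$ denote the first limit in \eqref{eq:limit}.

\emph{The first two limits agree.} The exponent $my^2/2-2y^3/3$ is maximal at $y=m/2$. Lemma~\ref{lem:inv}~\emph{ii)} and Laplace's method yield
\[W_\bt(m)=\big(\tilde S_\bt(\sigma)+o(1)\big)\,(8\pi)^{-1/2}\,m^{k+1/2}e^{m^3/24}.\]
For a single edge of weight zero, $I=-\rho'=2\beta\rho$ and so $\tilde S=1$. We recover the known estimate
\begin{equation}\label{eq:Z}
Z(m)\sim(8\pi)^{-1/2}m^{1/2}e^{m^3/24}.
\end{equation}
The first equality in \eqref{eq:limit} now follows from \eqref{eq:ratio}.

\emph{Identification.} These transforms converge to finite limits for all weights. Hence the law of $(\bT,L)$ under $\bP_m$ converges weakly, with all exponential moments, to a law $Q$ with transforms $\tilde S_\bt$. The law of the normalized tree $\sM_\lambda^1$ is the mixture of the $\bP_m$ with $m=m_\lambda$, and $m_\lambda\to\infty$ in probability. Since this tree converges to $\sM$, the matrix of distances between $k$ random points of $\sM$ has the same law as the matrix of distances between the leaves under $Q$. The former is almost surely that of a binary tree with positive edge lengths, and such a matrix determines the shape and the lengths. So $Q$ is the law of $(\bT,L)$ in $\sM$. \qed

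\subsection{The moments: Proof of Theorem~\ref{thm:moments}}

Let $j,p\ge1$. In \eqref{eq:rec2}, keep only $i=1$ in the single sum, and only the four pairs $(i,l)=(0,0)$, $(j,p)$, $(1,0)$, $(j-1,p)$ in the double sum. As $w_{0,0}=w_{1,0}=1$, this gives
\[(a-2)\,w_{j,p}\ge\tfrac12(a^2-3a+4)\,w_{j-1,p}>\tfrac12(a-1)(a-2)\,w_{j-1,p}.\]
Thus $v_{j,p}=w_{j,p}/\prod_{i=1}^j\frac{3i+p}2$ increases from $v_{0,p}=1$ to a limit $v_p\le\infty$.

Let $\pi_m$ be the probability distribution on $j\ge0$ proportional to $w_{j,0}(m/2)^{3j/2}/\Gamma(\frac{3j+1}2)$. By \eqref{eq:W} and \eqref{eq:ratio},
\[\frac{\bE_m[D^p]}{p!}=\sum_j\pi_m(j)\,r_j\,m^{p/2},\qquad r_j=\frac{w_{j,p}}{w_{j,0}}\,\frac{\Gamma(\frac{3j+1}2)}{2^{p/2}\,\Gamma(\frac{3j+p+1}2)}.\]
By \eqref{eq:uj}, $w_{j,0}\sim\frac3\pi(\frac32)^jj!$. Consequently, as $j\to\infty$ and uniformly in $m$,
\[r_j\sim\frac\pi3\,\frac{v_{j,p}}{\Gamma(1+p/3)}\,\frac{j^{p/3}}{(3j)^{p/2}},\qquad\quad\frac{\pi_m(j+1)}{\pi_m(j)}\sim\Big(\frac{m^3}{12j}\Big)^{1/2}.\]
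For each $\varepsilon>0$, the second estimate shows that $\pi_m$ gives mass $O(e^{-cm^3})$ to the set $\{j:|12j/m^3-1|>\varepsilon\}$. At $j=m^3/12$ we have $j^{p/3}(m/3j)^{p/2}=(2/3)^{p/3}$. Hence $\bE_m[D^p]$ converges to the expression in the theorem, whether or not $v_p$ is finite. By \eqref{eq:limit} it also converges to $\bE[D^p]<\infty$. \qed

\section{Short and long distances}\label{sec:tails}

\subsection{A first order equation}

From now on $\bt$ is a single edge, and constants do not depend on $\sigma$. Let $y_*\ge2$ be a large absolute constant. We consider two regimes.
\begin{itemize}
\item[(S)] $|\arg\sigma|\ge\pi/3$, with $y_0=y_*$ and $\delta(y)=y$.
\item[(L)] $\sigma\ge0$, with $y_0=\sigma+y_*$ and $\delta(y)=y-\sigma$.
\end{itemize}
Proposition~\ref{prop:uniform} applies to $\sigma$ and $\bar\sigma$ in both. In (S), this is because $|y-\sigma|\ge c(|y|+|\sigma|)$ on $\Omega(y_0)$. In (L), every $y\in\Omega(y_0)$ has $|y^3-\sigma^3|\ge(y_0^3-\sigma^3)/\sqrt2\ge(\sigma+1)^3-\sigma^3$, which forces $|y-\sigma|\ge1$.

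So \eqref{eq:jump} holds for all $y\ge y_0$, with $V=2J$ and $F=J'$. The bounds of Proposition~\ref{prop:uniform} give
\[P=\frac2{y-\sigma}-\frac1y+O(\delta^{-2}),\qquad F=-\frac{1+O(\delta^{-2})}{y\,(y-\sigma)^2}.\]
Take $\gamma=(y-\sigma)^2/y$ and $g=y^{-1}|y-\sigma|^{-2}$. On $[y,\infty)$, the main terms of $P$ and $F$ have derivatives $O(\delta(y)^{-2})$ and $O(g(y))$, respectively. Since $\eta_t-y\le ty^{-2}$, the hypotheses of Lemma~\ref{lem:linear} hold with an absolute constant $C_0$, and $\int_0^\infty e^{-t}F(\eta_t)\,dt=F(y)+O(g\delta^{-2})$. With \eqref{eq:limit}, we conclude that $H=I/(\rho\gamma)$ satisfies
\begin{equation}\label{eq:H}
\Big|\dot H-\frac1{(y-\sigma)^4}\Big|\le\frac C{\delta^2}\Big(|H|+\frac1{|y-\sigma|^4}\Big)\quad(y\ge y_0),\qquad\quad S(\sigma)=\frac{H(\infty)}2 .
\end{equation}
In both regimes $\int_{y_0}^\infty\delta^{-2}dy\le1$.

\subsection{The density: Proof of Theorem~\ref{thm:density}}

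Let $\sigma=-s$ with $|\arg s|\le2\pi/3$ and $|s|\ge2$, so that we are in regime (S). At $y_0$, both $w$ and $w^*$ equal $1/(s+O(1))$. Hence $I(y_0)=O(|s|^{-2})$ and $H(y_0)=O(|s|^{-4})$. Gr\"onwall's lemma and \eqref{eq:H} give $|H(y)|\le C|s|^{-4}\min(y,|s|)$. We insert this bound in \eqref{eq:H} and integrate, to obtain
\[\bE[e^{-sD}]=\frac12\int_{y_0}^\infty\frac{dy}{(y+s)^4}+O\Big(\frac{\log|s|}{|s|^4}\Big)=\frac1{6s^3}+O\Big(\frac{\log|s|}{|s|^4}\Big).\]
In particular the characteristic function is integrable, and $D$ has the density
\[f(r)=\frac1{2\pi i}\int_{\re s=1/r}e^{rs}\,\bE[e^{-sD}]\,ds .\]
As $r\to0$, the term $1/(6s^3)$ contributes $r^2/12$, and the error term contributes $O(r^3\log(1/r))$. Finally, $S$ is entire, so the contour can be moved to the two rays $\arg s=\pm2\pi/3$. The resulting integral is holomorphic in the sector $|\arg r|<\pi/6$. \qed

\subsection{The tail of the typical distance}

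\begin{prop}\label{prop:mgf}
For all $\sigma\ge0$,
\[\exp\big(\tfrac23\sigma^3\big)\le\bE[e^{\sigma D}]\le C\exp\big(\tfrac23(\sigma+y_*)^3\big).\]
The upper bound also holds under $\bP_m$ whenever $m\ge C(1+\sigma)$.
\end{prop}

\begin{proof}
Since $v_p\ge1$, Theorem~\ref{thm:moments} gives $\bE[D^{3l}]/(3l)!\ge(2/3)^l/l!$. Summing over $l$ yields the lower bound.

For the upper bound we use regime (L). There $|I(y_0)|\le C$, so $|H(y_0)|\le Ce^{2y_0^3/3}$ by \eqref{eq:rho}. By \eqref{eq:H} and Gr\"onwall's lemma, the same bound holds for $H$ on $[y_0,\infty)$, and thus for $S(\sigma)$. It follows also that $|I|\le Ce^{2y_0^3/3}\,y\rho$. By Lemma~\ref{lem:inv}~\emph{ii)} with $z_1=C(1+\sigma^2)\ge y_0^2/2$, Laplace's method and \eqref{eq:Z},
\[W(m)\le Ce^{2y_0^3/3}\,m^2Z(m)+Ce^{z_1m}\qquad(m\ge1).\]
The last term is at most $Cm^2Z(m)$ when $m^2\ge24z_1$, and \eqref{eq:ratio} completes the proof.
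\end{proof}

As $x\to\infty$, we therefore have $x^{-3/2}\log\bE[\exp(\theta\sqrt x\,D)]\to\frac23\max(\theta,0)^3$ for every real $\theta$; for $\theta<0$ this follows from Jensen's inequality. The limit is differentiable. So the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}, applied to $D/x$, gives
\begin{equation}\label{eq:tailD}
x^{-3/2}\log\bP(D>x)\longrightarrow-\sup_{\theta\ge0}\big(\theta-\tfrac23\theta^3\big)=-\frac{\sqrt2}3 .
\end{equation}

\subsection{The diameter: Proof of Theorem~\ref{thm:tail}}

Since $\diam\sM\ge D$, only the upper bound for the diameter remains. We reduce it to a component of finite mass using the following lemma, whose proof is the chaining argument of \cite{ABR}.

\begin{lem}\label{lem:chain}
For all large $\lambda$ and all $x$,
\[\bP\big(m_\lambda\notin(\tfrac32\lambda,3\lambda)\big)\le Ce^{-c\lambda},\qquad\bP(\diam\sM>x+1)\le\bP(\diam\sM^1_\lambda\ge x)+Ce^{-c\sqrt\lambda}.\]
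\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Take $\lambda=x^4$ in Lemma~\ref{lem:chain}. It then suffices to bound $\bP_m(\diam\ge x)$ uniformly over $m\in(\frac32x^4,3x^4)$.

Let $\mathcal B$ be the event that some ball of radius $1$ has measure less than $m^{-5}$. The CRT is coded by twice a Brownian excursion. Without the bias, $\mathcal B$ therefore requires this excursion to oscillate by at least $m^{-1/2}/4$ on an interval of length $m^{-5}$, which has probability at most $Cm^5e^{-cm^4}$. The normalized bias has second moment at most $Ce^{Cm^3}$. Hence $\bP_m(\mathcal B)\le Ce^{-cm^4}$.

Outside $\mathcal B$, two random points fall within distance $1$ of the two ends of a longest path with probability at least $m^{-10}$. Proposition~\ref{prop:mgf} with $\sigma=\sqrt{x/2}$ now gives
\[\bP_m(\diam\ge x)\le m^{10}e^{-\sigma(x-2)}\,\bE_m[e^{\sigma D}]+\bP_m(\mathcal B)\le\exp\Big(-\frac{\sqrt2}3x^{3/2}+O(x)\Big).\]
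Together with \eqref{eq:tailD}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
By \eqref{eq:Z}, the intensity \eqref{eq:intensity} is at most $C\sqrt m\,\exp(-m(m-2\lambda)^2/8)$ for $m\ge1$. So the probability that some mass lies in $[1,\frac32\lambda]\cup[3\lambda,\infty)$ is at most $Ce^{-c\lambda}$. Also $m_\lambda\ge1$ as soon as $B_t+\lambda t-t^2/2$ is positive on $[1,2]$. The first claim follows.

Next we consider the subcritical parameter $-\lambda/5$. By \eqref{eq:Z}, $\bE[\exp(2m^{3/2}A)]^{1/2}\le Ce^{m^3/6}$. Using \eqref{eq:intensity} and the Cauchy--Schwarz inequality, the expected number of trees $\sM^i_{-\lambda/5}$ with diameter at least $\lambda^{-1/2}$ is at most
\begin{equation}\label{eq:sub}
C\int_0^\infty m^{-5/2}\exp\Big(-\frac{\lambda^2m}{50}-\frac c{\lambda m}\Big)dm\le Ce^{-c\sqrt\lambda}.
\end{equation}

Couple the random graphs through the edge weights. Let $U$ be the vertex set of the largest component of $G(n,p_n(\lambda))$, and let $n^{1/3}\Delta_n(\lambda)$ be the diameter of its MST. Put $\lambda'=5\lambda/4$. Let $Y_n$ be the largest diameter of a tree in the minimum spanning forest of the graph induced by $G(n,p_n(\lambda'))$ on $[n]\setminus U$. The set $U$ spans a subtree of $M_n$, and every edge of $M_n$ outside $U$ with weight at most $p_n(\lambda')$ belongs to this forest. Therefore
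\[\Delta_n(\lambda')\le\Delta_n(\lambda)+2n^{-1/3}(Y_n+1).\]

Condition on $U$, with $n^{-2/3}|U|\in(\frac32\lambda,3\lambda)$, and let $n'=n-|U|$. For large $n$ we have $p_n(\lambda')\le p_{n'}(-\lambda/5)$. The weights outside $U$ are independent, conditioned only on $U$ being the largest component at $p_n(\lambda)$. That event has probability at least $\frac12$ when $\lambda$ and $n$ are large, by \eqref{eq:intensity} at the parameter $-\lambda/5$. Since the minimum spanning forest grows with the parameter, \eqref{eq:sub} gives
\[\limsup_{n\to\infty}\bP\big(\Delta_n(\lambda')>\Delta_n(\lambda)+3\lambda^{-1/2}\big)\le Ce^{-c\sqrt\lambda}.\]
Apply this along $\lambda_i=(5/4)^i\lambda$. For large $\lambda$ we have $\sum_i3\lambda_i^{-1/2}\le1$, and letting $n\to\infty$ yields
\[\bP(\diam\sM^1_{\lambda_i}>x+1)\le\bP(\diam\sM^1_\lambda\ge x)+Ce^{-c\sqrt\lambda}\]
for every $i$. The second claim follows as $i\to\infty$.
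\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{Ad} L.~Addario-Berry. The local weak limit of the minimum spanning tree of the complete graph. arXiv:1301.1667, 2013.
\bibitem{ABG10} L.~Addario-Berry, N.~Broutin, and C.~Goldschmidt. Critical random graphs: limiting constructions and distributional properties. \emph{Electron. J. Probab.}, 15, 2010.
\bibitem{ABG12} L.~Addario-Berry, N.~Broutin, and C.~Goldschmidt. The continuum limit of critical random graphs. \emph{Probab. Theory Related Fields}, 152:367--406, 2012.
\bibitem{ABGM} L.~Addario-Berry, N.~Broutin, C.~Goldschmidt, and G.~Miermont. The scaling limit of the minimum spanning tree of the complete graph. \emph{Ann. Probab.}, 45:3075--3144, 2017.
\bibitem{ABR} L.~Addario-Berry, N.~Broutin, and B.~Reed. Critical random graphs and the structure of a minimum spanning tree. \emph{Random Structures Algorithms}, 35:323--347, 2009.
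\bibitem{AS} L.~Addario-Berry and S.~Sen. Geometry of the minimal spanning tree of a random 3-regular graph. \emph{Probab. Theory Related Fields}, 180:553--620, 2021.
\bibitem{Al93} D.~Aldous. The continuum random tree III. \emph{Ann. Probab.}, 21:248--289, 1993.
\bibitem{Al97} D.~Aldous. Brownian excursions, critical random graphs and the multiplicative coalescent. \emph{Ann. Probab.}, 25:812--854, 1997.
\bibitem{Br} L.A.~Braunstein, S.V.~Buldyrev, R.~Cohen, S.~Havlin, and H.E.~Stanley. Optimal paths in disordered complex networks. \emph{Phys. Rev. Lett.}, 91:168701, 2003.
\bibitem{BM} N.~Broutin and J.-F.~Marckert. Convex minorant trees associated with Brownian paths and the continuum limit of the minimum spanning tree. arXiv:2307.12260, 2023.
\bibitem{BK} D.C.~Brydges and T.~Kennedy. Mayer expansions and the Hamilton--Jacobi equation. \emph{J. Stat. Phys.}, 48:19--49, 1987.
\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Springer, second edition, 1998.
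\bibitem{FO} P.~Flajolet and A.~Odlyzko. The average height of binary trees and other simple trees. \emph{J. Comput. System Sci.}, 25:171--213, 1982.
\bibitem{FSS} P.~Flajolet, B.~Salvy, and G.~Schaeffer. Airy phenomena and analytic combinatorics of connected graphs. \emph{Electron. J. Combin.}, 11:R34, 2004.
\bibitem{FM} A.~Frieze and C.~McDiarmid. Algorithmic theory of random graphs. \emph{Random Structures Algorithms}, 10:5--42, 1997.
\bibitem{JR} T.S.~Jackson and N.~Read. Theory of minimum spanning trees I: Mean-field theory and strongly disordered spin-glass model. \emph{Phys. Rev. E}, 81:021130, 2010.
\bibitem{Ja} S.~Janson. Brownian excursion area, Wright's constants in graph enumeration, and other Brownian areas. \emph{Probab. Surv.}, 4:80--145, 2007.
\bibitem{JS} S.~Janson and J.~Spencer. A point process describing the component sizes in the critical window of the random graph evolution. \emph{Combin. Probab. Comput.}, 16:631--658, 2007.
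\bibitem{Lo} G.~Louchard. Kac's formula, L\'evy's local time and Brownian excursion. \emph{J. Appl. Probab.}, 21:479--499, 1984.
\bibitem{Mak} L.~Makowiec. Fixed forests in the minimum spanning tree and cubic volume growth. arXiv:2608.10654, 2026.
\bibitem{NP} A.~Nachmias and Y.~Peres. Critical random graphs: diameter and mixing time. \emph{Ann. Probab.}, 36:1267--1286, 2008.
\bibitem{NT} A.~Nachmias and P.~Tang. The wired minimal spanning forest on the Poisson-weighted infinite tree. arXiv:2207.09305, 2022.
\bibitem{Ol} F.W.J.~Olver. \emph{Asymptotics and Special Functions}. Academic Press, 1974.
\bibitem{RW} V.~Rivasseau and Z.~Wang. How to resum Feynman graphs. \emph{Ann. Henri Poincar\'e}, 15:2069--2083, 2014.
\bibitem{Sp} J.~Spencer. Enumerating graphs and Brownian motion. \emph{Comm. Pure Appl. Math.}, 50:291--294, 1997.
\bibitem{Wr} E.M.~Wright. The number of connected sparsely edged graphs. \emph{J. Graph Theory}, 1:317--330, 1977.
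\end{thebibliography}
}

\end{document}
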